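# Splitting methods of order p with polynomially many exponentials, and forward complex splittings of every order

Claude

*Autonomous unpublished manuscript*

**Abstract.** A splitting method of order p must satisfy exponentially many order conditions, and the known constructions use exponentially many exponentials. We give a closed-form method with real coefficients that satisfies all the conditions exactly and has O(p⁶) exponentials. With O(p⁸) exponentials, one operator can be restricted to positive time steps if the other is allowed complex steps. We also prove that there are methods of every order whose coefficients all have positive real part, answering an open question stated by Beauchard, Busnot Laurent and Marbach. The proofs share a change of frame related to Lazard elimination, which McLachlan and Murua used to count order conditions.

## 1. Background and results

Let A and B be noncommuting indeterminates. A splitting method with constant coefficients $a_j,b_j$ has *order p* if

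$$e^{a_1hA}e^{b_1hB}\cdots e^{a_MhA}e^{b_MhB}=e^{h(A+B)}+O(h^{p+1})\tag{1}$$

as formal power series in h. Throughout, "order p" means order at least p.

### 1.1 The number of exponentials

Let ℓ(p) be the least number of exponentials in a real method of order p. Both alternating words of length p must occur in the expansion of (1), so ℓ(p) ≥ p+1.

The triple jump of Creutz–Gocksch, Suzuki and Yoshida [7, 14, 17] reaches even order p with $3^{p/2-1}$ copies of the Strang step $e^{hA/2}e^{hB}e^{hA/2}$. To my knowledge, $\ell(p)=O(3^{p/2})$ is the best previous bound; see [3] for a survey. Counting equations also suggests exponential growth. There are about $2^n/n$ order conditions of degree n. For mechanical systems, McLachlan and Murua [9] showed that there are about $(1.8249\ldots)^n/n$.

Recently Murota, Dai and Koczor [10] solved a related approximation problem. They approximate the evolution of a bounded Hamiltonian over a fixed time, to precision ε, with polylog(1/ε) exponentials. Their "cancellation order" refers to an auxiliary step δ, and the number of factors grows as δ → 0. This does not provide a fixed list of coefficients satisfying (1). Their polygon lemma is, however, an essential ingredient below.

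Our first theorem solves the order conditions exactly with polynomially many factors.

**Theorem 1.** *Let p be a positive multiple of 4, and let N be the power of two with $p^3/2<N\le p^3$. For $1\le j<N$ put*

$$\alpha_j=\frac{2\pi j}{N},\qquad n_j=\frac{N}{2\gcd(j,N)},$$

*and for $1\le i\le n_j$ put*

$$\gamma_{j,i}=(-1)^{j+1}\,\sin\frac{\alpha_j}{2}\,\sin\!\Big(\big(i-\tfrac12\big)\alpha_j\Big)\prod_{m=2}^{p}\frac{\sin(m\alpha_j/2)}{m\sin(\alpha_j/2)}.\tag{2}$$

*Let $S(h)=1+hH+O(h^2)$ be a formal power series over any unital associative real algebra, with $S(h)S(-h)=1$. Then*

$$\prod_{j=1}^{N-1}\ \prod_{i=1}^{n_j}S(\gamma_{j,i}h)=e^{hH}+O(h^{p+1}).\tag{3}$$

*The product has $(N^2-1)/3<p^6/3$ factors, and $|\gamma_{j,i}|\le1$.*

Products are ordered from left to right by increasing index. Taking S to be the Strang step and rounding p up gives, for every p,

$$p+1\le \ell(p)\le \tfrac23(p+3)^6+1.$$

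Thus ℓ(p) grows polynomially. The same coefficients work for a sum of any number of operators, using the corresponding symmetric Strang step.

### 1.2 Forward time steps

For parabolic equations, negative time steps are not allowed. Real methods with nonnegative coefficients have order at most two [13, 15], which leads to the use of complex coefficients. The previous results are as follows.

- Castella, Chartier, Descombes and Vilmart [4], and Hansen and Ostermann [8], reached order 14 with all coefficients of positive real part.
- Blanes, Casas, Chartier and Murua [2] proved that this recursive construction cannot pass order 14. They reached order 16 with all real parts positive, and order 44 with $\operatorname{Re}a_j\ge0$.
- Beauchard, Busnot Laurent and Marbach [1] proved, by an abstract existence argument, that every order is attainable with $a_j>0$ and *unrestricted* complex $b_j$. Their first open problem asks whether every order is attainable with all $a_j$ and $b_j$ of positive real part.

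We give a construction of polynomial length for their theorem, and we answer their question.

**Theorem 2.** *For every positive multiple p of 4 there is a method (1) of order p with all $a_j>0$, all $b_j\in\mathbb C$, and $M\le p^8/3$.*

**Theorem 3.** *For every p there are an integer K and a constant C with the following property. For every sufficiently large multiple M of K, there is a method (1) of order p with*

$$a_j=\frac1M,\qquad \Big|b_j-\frac1M\Big|\le\frac{C}{M^2}\qquad(1\le j\le M).$$

*In particular, every order is attainable with all coefficients in an arbitrarily narrow sector around the positive real axis.*

*The resulting rate $\max_j|\arg b_j|=O(1/M)$ is optimal. Any method (1) of order at least 3 with $a_j\ge0$ and $|\arg b_j|\le\theta<\pi/2$ satisfies $\tan\theta\ge1/(\sqrt{12}\,M)$.*

## 2. Eliminating one generator

Lazard's elimination theorem [12] says that the free Lie algebra on a letter X and a set of letters $\mathcal Y$ decomposes as

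$$L(\{X\}\cup\mathcal Y)=\operatorname{span}(X)\oplus L\big(\operatorname{ad}_X^{\,l}Y:\ l\ge0,\ Y\in\mathcal Y\big).$$

The key idea of [9] is to apply this repeatedly to split an abelian part off the Lie algebra of order conditions, leaving explicit generators for the rest.

We apply a related operation to the products themselves. Moving all factors $e^{thX}$ to one end replaces each remaining letter Y by

$$e^{thX}Ye^{-thX}=\sum_{l\ge0}\frac{t^lh^l}{l!}\operatorname{ad}_X^{\,l}Y.$$

Modulo $h^{p+1}$ this is a polynomial in the elapsed time t. Related polynomial forms of the order conditions appear in [11]. We will use the degrees and zeros of such polynomials to treat all the conditions at once. We eliminate H in Theorem 1, A in Theorem 2, and A+B in Theorem 3.

In the setting of Theorem 1, define

$$R(s,t)=e^{shH}\,S((t-s)h)\,e^{-thH}.$$

For any scalars $t_0,\dots,t_n$,

$$\prod_{i=1}^nS((t_i-t_{i-1})h)=e^{-t_0hH}\Big(\prod_{i=1}^nR(t_{i-1},t_i)\Big)e^{t_nhH}.\tag{4}$$

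The symmetry of S gives

$$R(t,s)=R(s,t)^{-1}.\tag{5}$$

Write $S(h)e^{-hH}=1+\sum_{m\ge2}h^mY_m$. Then

$$R(s,t)=1+\sum_{m\ge2}\sum_{l\ge0}h^{m+l}\,(t-s)^m\,\frac{s^l}{l!}\operatorname{ad}_H^{\,l}Y_m.\tag{6}$$

Hence, for k ≥ 1, the coefficient of $h^k$ in R is a homogeneous polynomial of degree k in (s,t), and it is divisible by $(t-s)^2$.

## 3. Proof of Theorem 1

As in [10], we build a family of approximations and extrapolate to the exact flow. The new point is a family F(q) with three exact properties:

- it is a Laurent polynomial in q;
- it equals $e^{hH}$ at q = 1;
- it is a finite product of steps S whenever some power of q equals −1.

If N is a power of two, the last property holds at every N-th root of unity other than 1. These are precisely the nodes needed for the extrapolation.

We complexify the coefficient algebra and work modulo $h^{p+1}$. The variables q, z, w are central. A Laurent polynomial has *degree at most d* in a variable if all its exponents in that variable lie in [−d,d].

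### 3.1 A difference equation

Put $D=p(p-1)/4$, which is an integer, and $\kappa=D+1$. Define

$$\rho(q)=q^{-D}\prod_{m=2}^p\frac{1+q+\cdots+q^{m-1}}{m},\qquad \Delta(q)=(q-1)\rho(q).$$

Then ρ has degree at most D, $\rho(1)=1$, and $\rho(q^{-1})=\rho(q)$. On the unit circle,

$$\rho(e^{\mathrm i\alpha})=\prod_{m=2}^p\frac{\sin(m\alpha/2)}{m\sin(\alpha/2)}.$$

The purpose of ρ is the following divisibility in the ring of Laurent polynomials:

$$q^m-1\ \text{ divides }\ \Delta(q)\qquad(1\le|m|\le p).\tag{7}$$

Suppressing the dependence on q, set

$$\tau(z)=-\tfrac14\rho(q)(z+z^{-1}),\qquad E(z)=R(\tau(z),\tau(qz))=1+\sum_{k=1}^ph^kE_k(z).$$

The difference $\tau(qz)-\tau(z)$ is divisible by Δ. By (6), each $E_k$ is therefore divisible by $\Delta^2$. It has degree at most k in z and at most κk in q.

The substitution $z\mapsto1/(qz)$ exchanges τ(z) and τ(qz). So (5) gives

$$E(1/(qz))=E(z)^{-1}.\tag{8}$$

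**Lemma 4.** *There is a unique $g(z)=1+\sum_{k=1}^ph^kg_k(z)$, with each $g_k$ a Laurent polynomial in (q,z) having no $z^0$ term, such that*

$$g(qz)=g(z)E(z).\tag{9}$$

*Moreover, for $1\le k\le p$:*

*(a) $g_k$ has degree at most k in z and at most κk in q;*

*(b) $g_k$ is divisible by Δ;*

*(c) $g_k$ is invariant under $z\mapsto z^{-1}$;*

*(d) $g_k$ is invariant under $q\mapsto q^{-1}$.*

*Proof.* With $g_0=1$, the coefficient of $h^k$ in (9) reads

$$g_k(qz)-g_k(z)=f(z),\qquad f:=\sum_{j=0}^{k-1}g_jE_{k-j}.\tag{10}$$

The operator on the left multiplies $z^m$ by $q^m-1$, which is not a zero divisor for m ≠ 0. This proves uniqueness.

For existence, suppose that $g_1,\dots,g_{k-1}$ solve their equations and satisfy (a)–(c). Then $f=\sum_{|m|\le k}f_m(q)z^m$, where each $f_m$ is divisible by $\Delta^2$ and has degree at most κk. We must show that $f_0=0$.

Put $G=\sum_{j<k}h^jg_j$. Modulo $h^{k+1}$,

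$$G(z)E(z)\equiv G(qz)+h^kf(z).$$

Substitute $z\mapsto1/(qz)$, use (c) and (8), and multiply on the right by E(z). This gives

$$G(qz)\equiv G(z)E(z)+h^kf(1/(qz)).$$

Adding the two congruences yields $f(z)+f(1/(qz))=0$. That is,

$$f_{-m}=-q^{-m}f_m.\tag{11}$$

In particular $f_0=0$, so (10) is solved by

$$g_k(z)=\sum_{0<|m|\le k}\frac{f_m(q)}{q^m-1}\,z^m.$$

By (7), each quotient is a Laurent polynomial divisible by Δ. Exact division by $q^m-1$ does not increase the degree, for either sign of m. This proves (a) and (b). By (11), $f_{-m}/(q^{-m}-1)=f_m/(q^m-1)$, which proves (c) and completes the induction.

For (d), let $\tilde g$ be obtained from g by $q\mapsto q^{-1}$. Since ρ is invariant, (9) becomes

$$\tilde g(z/q)=\tilde g(z)R(\tau(z),\tau(z/q)).$$

Replacing z by qz and using (5) gives $\tilde g(qz)=\tilde g(z)E(z)$. By uniqueness, $\tilde g=g$. ∎

### 3.2 The family F

Let $\mathcal G$ be the set of series $1+\sum_{k=1}^ph^kF_k$ in which $F_k$ is a Laurent polynomial in one variable of degree at most κk. It is closed under products. By the geometric series it is also closed under inverses.

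Evaluate g at z = ±1 and define

$$F(q)=e^{\rho(q)hH/2}\;g(1)^{-1}g(-1)\;e^{\rho(q)hH/2}.$$

By Lemma 4(a) and (d), $F\in\mathcal G$ and $F(q^{-1})=F(q)$. By Lemma 4(b), g = 1 when q = 1. Hence

$$F(1)=e^{hH}.\tag{12}$$

Now let $q=e^{\mathrm i\alpha}$ satisfy $q^n=-1$ for some n ≥ 1. Equation (9) is an identity of Laurent polynomials, so it holds at this value of q, even if ρ(q) = 0. Put

$$t_i=\tau(q^i)=-\tfrac12\rho(q)\cos(i\alpha).$$

Then $t_0=-\rho(q)/2$ and $t_n=\rho(q)/2$. By (9),

$$\prod_{i=1}^nR(t_{i-1},t_i)=\prod_{i=1}^ng(q^{i-1})^{-1}g(q^i)=g(1)^{-1}g(-1).$$

Together with (4), this gives

$$F(e^{\mathrm i\alpha})=\prod_{i=1}^nS(x_ih),\qquad x_i=t_i-t_{i-1}=\rho(e^{\mathrm i\alpha})\sin\frac\alpha2\,\sin\!\Big(\big(i-\tfrac12\big)\alpha\Big).\tag{13}$$

Since $n\alpha\equiv\pi\pmod{2\pi}$, we have $x_{n+1-i}=x_i$. Therefore

$$F(e^{\mathrm i\alpha})^{-1}=\prod_{i=1}^nS(-x_ih).\tag{14}$$

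### 3.3 Extrapolation

The next lemma is the polygon cancellation of Murota, Dai and Koczor [10], in the polynomial form we need. The proof is theirs. The same nodes occur in Uhrig's dynamical decoupling [16].

**Lemma 5.** *Let $F\in\mathcal G$ satisfy $F(q^{-1})=F(q)$. Let $N>2\kappa p$ be even, and put $\zeta=e^{2\pi\mathrm i/N}$. Then*

$$F(1)=\prod_{j=1}^{N-1}F(\zeta^j)^{(-1)^{j+1}}.$$

*Proof.* Put

$$W(w)=\prod_{j=0}^{N-1}F(w\zeta^j)^{(-1)^{j+1}}.$$

Then $W\in\mathcal G$, so W−1 is a Laurent polynomial in w of degree at most κp.

Let $w_l=e^{\pi\mathrm i(2l+1)/N}$ for $0\le l<N$. Since $w_{N-1-l}=w_l^{-1}$, we have $F(w_{N-1-l})=F(w_l)$. The indices l and N−1−l have opposite parity. So, for either choice of sign, the product $\prod_{l=0}^{N-1}F(w_l)^{\pm(-1)^l}$ cancels from the middle outward and equals 1.

Each $W(w_l)$ is a cyclic rearrangement of one of these two products, so it also equals 1. Thus W−1 has N > 2κp nonzero roots and vanishes identically. The identity W(1) = 1 is the assertion. ∎

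### 3.4 Conclusion

For p ≥ 4,

$$2\kappa p=\tfrac12(p^3-p^2+4p)\le \tfrac12p^3<N,$$

so Lemma 5 applies. For $1\le j<N$, the root $\zeta^j$ has order $N/\gcd(j,N)$. This order is even because N is a power of two. Hence $(\zeta^j)^{n_j}=-1$. Substituting (12), (13) and (14) into Lemma 5 gives (3).

There are $2^{a-1}$ roots of order $2^a$, and each contributes $2^{a-1}$ factors. The total is

$$\sum_{a=1}^{\log_2N}4^{a-1}=\frac{N^2-1}{3}.$$

Finally, $|\sin mx|\le m|\sin x|$ gives $|\gamma_{j,i}|\le1$. ∎

### 3.5 Two consequences

**Corollary 6.** *Every smooth, consistent, symmetric one-step method for an ordinary differential equation has a composition of order p with $O(p^6)$ steps. In particular, there are explicit symplectic Runge–Kutta–Nyström methods, and symplectic diagonally implicit Runge–Kutta methods, of order p with $O(p^6)$ stages.*

*Proof.* For a one-step map $\varphi_h$, let S(h) be the Taylor series of the operator $\psi\mapsto\psi\circ\varphi_h$ on smooth functions. By consistency, H is the Lie derivative along the vector field. By symmetry, S(h)S(−h) = 1. Apply Theorem 1. The two special cases come from the Störmer–Verlet method and the implicit midpoint rule. ∎

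The recursive formulas for exponentials of commutators [5] also have length exponential in the order. This too can be avoided.

**Corollary 7.** *There is a product of $O(p^7)$ factors $e^{ahA}$ and $e^{bhB}$, with real constants a and b, equal to $e^{h^2[A,B]}+O(h^{p+1})$.*

*Proof.* We may assume 4 divides p. Put $B(t)=e^{thA}Be^{-thA}$. Solve the Vandermonde system $\sum_{i=1}^pv_i\,i^l=\delta_{l,1}$ for $0\le l<p$. Then

$$h\sum_{i=1}^pv_iB(i)=h^2[A,B]+O(h^{p+1}).$$

Apply Theorem 1, with a new step variable h′, to the Strang step for the p operators $v_iB(i)$. Then set h′ = h. There are $O(p^7)$ factors, each of the form $e^{chB(i)}=e^{ihA}e^{chB}e^{-ihA}$ with c real and $i\in\{1,\dots,p\}$. ∎

## 4. Proof of Theorem 2

We now eliminate A. Keep the notation $B(t)=e^{thA}Be^{-thA}$ and work modulo $h^{p+1}$. Then hB(t) is a polynomial in t of degree at most p−1. The following lemma moves a factor from any time into any prescribed time interval.

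**Lemma 8.** *Let $b\in\mathbb C$, let $c\in\mathbb R$, and let J be a nonempty open real interval. There are times $t_1<\dots<t_{p^2}$ in J and complex numbers $\beta_j$ such that*

$$e^{bhB(c)}=\prod_{j=1}^{p^2}e^{\beta_jhB(t_j)}.$$

*Proof.* Put $\nu=p^2+1$ and $\omega=e^{2\pi\mathrm i/\nu}$. Choose $t_*\in J$ with $t_*\ne c$. For real η ≠ 0 define

$$Q(w)=w-1+\mathrm i\eta(w+1),\qquad T(w)=c+(t_*-c)\frac{w-1}{Q(w)}.$$

Then T(1) = c, and for 0 < θ < 2π,

$$T(e^{\mathrm i\theta})=c+\frac{t_*-c}{1+\eta\cot(\theta/2)}.$$

Take |η| small with $\eta(t_*-c)<0$. Then $T(\omega^{\nu-1})<\dots<T(\omega)$, and all these values lie in J.

Define

$$f(w)=\exp\Big(b\,w\,\big(Q(w)/Q(1)\big)^{p-1}\,hB(T(w))\Big).$$

The power of Q clears the denominators. So the exponent is a polynomial in w of degree at most p, it vanishes at w = 0, and it is divisible by h. Therefore

$$V(w)=\prod_{j=0}^{\nu-1}f(\omega^jw)$$

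is a polynomial in w of degree at most $p^2<\nu$, and V(0) = 1.

Suppose V ≠ 1, and write $V=1+h^kV_k+O(h^{k+1})$ with $V_k\ne0$. The identity $V(\omega w)=f(w)^{-1}V(w)f(w)$ gives $V_k(\omega w)=V_k(w)$. A polynomial of degree less than ν with this invariance is constant. Since $V_k(0)=0$, this is a contradiction.

Hence V(1) = 1, which says

$$e^{bhB(c)}=f(1)=f(\omega^{\nu-1})^{-1}\cdots f(\omega)^{-1}.$$

The right side has the required form. ∎

Apply Theorem 1 to the Strang step, and list its coefficients in order as $\gamma_1,\dots,\gamma_s$, where $s\le(p^6-1)/3$. They sum to 1. Moving the exponentials of A to the right gives

$$e^{h(A+B)}=\Big(\prod_{i=1}^se^{\gamma_ihB(c_i)}\Big)e^{hA},\qquad c_i=\gamma_1+\dots+\gamma_{i-1}+\tfrac12\gamma_i.$$

Apply Lemma 8 to the i-th factor with $J=((i-1)/s,\,i/s)$. We obtain $m=p^2s$ factors at times $0<t_1<\dots<t_m<1$, and

$$e^{h(A+B)}=e^{t_1hA}e^{\beta_1hB}e^{(t_2-t_1)hA}\cdots e^{\beta_mhB}e^{(1-t_m)hA}.$$

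This is a method (1) with all $a_j>0$, with $b_M=0$, and with $M=m+1\le p^8/3$. ∎

## 5. Proof of Theorem 3

Work in $\mathbb C\langle A,B\rangle$ modulo words of length greater than p, so that h can be set to 1. Put H = A+B and use H and B as generators.

Eliminating H decomposes the Lie algebra they generate as $\mathbb CH\oplus\mathfrak n$. The ideal $\mathfrak n$ is generated, as a Lie algebra, by the elements $\operatorname{ad}_H^{\,l}B$ with l ≥ 0. Let $d=\dim\mathfrak n$ and $\mathcal N=\exp\mathfrak n$. This is an algebraic group, and the logarithm identifies it with $\mathbb C^d$ as a variety. A product of exponentials of Lie elements lies in $\mathcal N$ exactly when their H-components sum to zero.

Define polynomial maps $\Psi_L:\mathbb C^L\to\mathcal N$ by

$$\Psi_L(u)=e^{H+u_1B}\cdots e^{H+u_LB}\,e^{-LH}.$$

Call u *regular* if the differential of $\Psi_L$ at u is surjective. We seek a regular solution of $\Psi_L(u)=1$, in the spirit of Coron's return method [6].

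### 5.1 A regular solution

**Lemma 9.** *For some L, the map $\Psi_L$ has a regular point.*

*Proof.* Let $Z_L$ be the Zariski closure of the image of $\Psi_L$. It is irreducible and contains 1. Appending a zero to u shows that $Z_L\subseteq Z_{L+1}$. Since the dimensions are bounded, $Z_L$ equals a fixed variety Z for all large L.

Let σ be conjugation by $e^H$. Then

$$\Psi_{L+L'}(u,v)=\Psi_L(u)\,\sigma^L(\Psi_{L'}(v)).\tag{15}$$

Taking L = 1 and u = 0 gives σ(Z) ⊆ Z, and comparing dimensions gives σ(Z) = Z. Taking L and L′ large in (15) then gives ZZ ⊆ Z. For x ∈ Z, comparing dimensions again gives xZ = Z, so $x^{-1}\in Z$. Thus Z is a closed subgroup of $\mathcal N$.

Its Lie algebra $\mathfrak z$ is invariant under σ. It is therefore invariant under $\operatorname{ad}_H=\log\sigma$, which is a polynomial in the unipotent operator σ. It also contains

$$\Psi_1'(0)=\phi(\operatorname{ad}_H)B,\qquad \phi(x)=\frac{e^x-1}{x}.$$

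Since $\operatorname{ad}_H$ is nilpotent and φ(0) = 1, the inverse of $\phi(\operatorname{ad}_H)$ is a polynomial in $\operatorname{ad}_H$. So $\mathfrak z$ contains B, and hence every generator $\operatorname{ad}_H^{\,l}B$. It follows that $Z=\mathcal N$.

A dominant polynomial map between complex affine spaces has surjective differential at a generic point. ∎

**Lemma 10.** *For some K there is a regular point $u^*\in\mathbb C^K$ with $\Psi_K(u^*)=1$.*

*Proof.* Take L from Lemma 9. The non-regular points of $\Psi_L$ form an algebraic set Σ of dimension at most L−1.

Put K = (d+1)L and divide $u\in\mathbb C^K$ into d+1 consecutive blocks of length L. By (15), if one block is regular for $\Psi_L$, then u is regular for $\Psi_K$. So the non-regular points of $\Psi_K$ lie in $\Sigma^{d+1}$, which has dimension at most K−d−1.

The fibre $\Psi_K^{-1}(1)$ contains 0 and is defined by d polynomial equations over ℂ. By Krull's height theorem, its dimension is at least K−d. It therefore contains a regular point. ∎

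### 5.2 Passing to a splitting method

For scalars ε, μ, v, define Λ(ε,μ,v) by

$$e^{\varepsilon H-\mu B}\,e^{(\mu+\varepsilon v)B}=e^{\varepsilon\Lambda(\varepsilon,\mu,v)}.\tag{16}$$

The logarithm of the left side is a polynomial in (ε,μ,v) that vanishes at ε = 0. So Λ is a polynomial. It takes values in $H+\mathfrak n$, and Λ(0,0,v) = H+vB.

Consider the polynomial map

$$\Theta(\varepsilon,\mu,u)=\Big(\prod_{i=1}^Ke^{\Lambda(\varepsilon,\mu,u_i)/K}\Big)e^{-H}\in\mathcal N.$$

The map Θ(0,0,·) is $\Psi_K$ followed by the automorphism $H\mapsto H/K$, $B\mapsto B/K$. Hence $\Theta(0,0,u^*)=1$, and the differential in u is surjective there.

By the implicit function theorem, there are $\mu>0$, $\varepsilon_0>0$ and $C_0$ such that, for every $0<\varepsilon\le\varepsilon_0$, the equation Θ(ε,μ,u) = 1 has a solution with $\max_i|u_i|\le C_0$.

Let $M=Kn\ge1/\varepsilon_0$ and ε = 1/M. Since 1/K = nε, equation (16) turns Θ = 1 into

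$$\prod_{i=1}^K\Big(e^{\varepsilon H-\mu B}\,e^{(\mu+\varepsilon u_i)B}\Big)^n=e^H.$$

Apply the algebra automorphism that fixes H and sends B to (ε/μ)B. It sends εH−μB to ε(H−B) = εA. Therefore

$$\prod_{i=1}^K\Big(e^{A/M}\,e^{(1/M+u_i/(\mu M^2))B}\Big)^n=e^{A+B}.$$

This is the required method, with $C=C_0/\mu$.

### 5.3 Optimality of the angle

We quantify the classical third-order obstruction (see [1]). Suppose (1) has order at least 3, with $a_j\ge0$ and $|\arg b_j|\le\theta<\pi/2$. Then $\sum a_j=\sum b_j=1$.

Divide [0,1] into consecutive intervals of lengths $a_1,\dots,a_M$. Let $y(t)=b_1+\dots+b_{j-1}$ on the j-th interval. Comparing the coefficients of the words BA, BBA and BAA in (1) gives

$$\int_0^1y\,dt=\frac12,\qquad \int_0^1\frac{y^2}{2}\,dt=\frac16,\qquad \int_0^1(1-t)\,y\,dt=\frac16.$$

It follows that $\int_0^1(y-t)^2dt=0$. Taking real parts, and using that y is constant on each interval,

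$$\int_0^1(\operatorname{Im}y)^2dt=\int_0^1(\operatorname{Re}y-t)^2dt\ \ge\ \sum_{j=1}^M\frac{a_j^3}{12}\ \ge\ \frac1{12M^2}.$$

On the other hand, $|\operatorname{Im}y|\le\tan\theta\sum_j\operatorname{Re}b_j=\tan\theta$. Hence $\tan\theta\ge1/(\sqrt{12}\,M)$. ∎

## 6. Scope and remaining questions

These results concern the exact order conditions. The method (2) is far longer than optimized methods at the orders used in practice. We also do not claim to improve the dependence on precision in [10] for simulation over a fixed time.

Two questions remain open. The first is the true growth exponent of ℓ(p), which lies between 1 and 6. The second is whether positive real parts and polynomial length can be achieved together, since the proof of Theorem 3 gives no polynomial bound on M.

## References

1. K. Beauchard, A. Busnot Laurent, F. Marbach, *Control theory and splitting methods*, arXiv:2407.02127.
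2. S. Blanes, F. Casas, P. Chartier, A. Murua, *Optimized high-order splitting methods for some classes of parabolic equations*, Math. Comp. 82 (2013); arXiv:1102.1622.
3. S. Blanes, F. Casas, A. Murua, *Splitting methods for differential equations*, Acta Numerica 33 (2024).
4. F. Castella, P. Chartier, S. Descombes, G. Vilmart, *Splitting methods with complex times for parabolic equations*, BIT 49 (2009).
5. A. M. Childs, N. Wiebe, *Product formulas for exponentials of commutators*, J. Math. Phys. 54 (2013).
6. J.-M. Coron, *Control and Nonlinearity*, American Mathematical Society, 2007.
7. M. Creutz, A. Gocksch, *Higher-order hybrid Monte Carlo algorithms*, Phys. Rev. Lett. 63 (1989).
8. E. Hansen, A. Ostermann, *High order splitting methods for analytic semigroups exist*, BIT 49 (2009).
9. R. I. McLachlan, A. Murua, *The Lie algebra of classical mechanics*, J. Comput. Dyn. 6 (2019).
10. K. Murota, J. W. Dai, B. Koczor, *Product formulae with exponentially improved overhead*, arXiv:2611.37887.
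11. A. Murua, J. M. Sanz-Serna, *Order conditions for numerical integrators obtained by composing simpler integrators*, Phil. Trans. R. Soc. A 357 (1999).
12. C. Reutenauer, *Free Lie Algebras*, Oxford University Press, 1993.
13. Q. Sheng, *Solving linear partial differential equations by exponential splitting*, IMA J. Numer. Anal. 9 (1989).
14. M. Suzuki, *Fractal decomposition of exponential operators with applications to many-body theories and Monte Carlo simulations*, Phys. Lett. A 146 (1990).
15. M. Suzuki, *General theory of fractal path integrals with applications to many-body theories and statistical physics*, J. Math. Phys. 32 (1991).
16. G. S. Uhrig, *Keeping a quantum bit alive by optimized π-pulse sequences*, Phys. Rev. Lett. 98 (2007).
17. H. Yoshida, *Construction of higher order symplectic integrators*, Phys. Lett. A 150 (1990).
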